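\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\lab}{lab}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\QQ}{\mathbb{Q}}

\title{Counting subgraphs in time $n^{o(k)}$\\ in graphs of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every known algorithm that counts the copies of an arbitrary $k$-node pattern $H$ in an arbitrary $n$-node host $G$ has an exponent linear in $k$. We ask which hosts allow a sublinear exponent. We prove that if the neighbourhoods of $G$ have bounded VC-dimension, then the homomorphisms, copies and induced copies of every $H$ can be counted deterministically in time $f(k)\,n^{o(k)}$. This covers all biclique-free graphs, all semi-algebraic graphs of bounded complexity, and every hereditary class with $2^{o(n^2)}$ graphs on $n$ nodes. The result extends to no further hereditary class unless it extends to all graphs: in any hereditary class of unbounded VC-dimension, counting $2k$-node patterns is as hard as counting $k$-node patterns in general. For hosts of bounded degeneracy we obtain the smaller exponent $o(\alpha(H))$, where $\alpha$ is the independence number, and so beat the dag treewidth exponent for induced copies on every pattern where it is large.

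The main new tool is a sparsification theorem, which turns $\binom k2$ constraints of bounded VC-dimension into a short sum of tensor networks with $O(k\log n)$ wires. We combine it with a contraction algorithm of the kind behind the recent refutations of the Exponential Time Hypothesis, for which we give a complete proof.
\end{abstract}

\section{Introduction}

We consider subgraph counting when the host comes from a class of graphs $\cG$:
\begin{quote}
\textbf{Input:} a $k$-node \emph{pattern} $H$ and an $n$-node \emph{host} $G\in\cG$\\
\textbf{Output:} how many $k$-node subsets of $G$ induce a copy of $H$
\end{quote}
If $\cG$ is unrestricted, the algorithm of Ne\v{s}et\v{r}il and Poljak~\cite{NP} takes time $n^{\omega k/3+O(1)}$, where $\omega$ is the exponent of matrix multiplication. The conjecture that this is optimal for cliques was recently refuted~\cite{VWZ}, but as far as we know the best exponent is still linear in $k$.

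Bressan~\cite{Bressan} asked whether this linear exponent can be beaten when the host is sparse. For hosts of bounded degeneracy he obtained the exponent $k/4+2$, and more precisely the exponent $\tau(H)$, the \emph{dag treewidth} of the pattern. He also showed that the Exponential Time Hypothesis (ETH) rules out the exponent $o(\tau(H)/\log\tau(H))$. A constant exponent is possible in nowhere dense classes~\cite{GS}, but the problem is already $\#\mathrm{W}[1]$-hard under bounded degeneracy~\cite{BR}.

In the autumn of 2026, OpenAI and Anthropic announced refutations of ETH~\cite{OpenAI,Anthropic}. At their core is the fact that a tensor network with small nodes can be evaluated in time subexponential in its number of wires. This does not by itself speed up subgraph counting. A pattern imposes $\binom k2$ constraints, so the natural network has $\Theta(k^2\log n)$ wires, while the new technique divides the exponent by only about $\sqrt{\log k}$.

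In this work we identify the property of the host that closes this gap. It is bounded VC-dimension, a condition far weaker than sparsity that is met by many classes of dense graphs.

\subsection{Results}

We first state the bounds and then the tools behind them. We write $\hom(H,G)$, $\sub(H,G)$ and $\ind(H,G)$ for the numbers of homomorphisms, copies and induced copies of $H$ in $G$. Logarithms are binary, and
\[
\gamma(x)=\frac{(\log\log x)^{3/2}}{(\log x)^{1/2}}\quad\text{for }x\ge 16,\qquad \gamma(x)=1\quad\text{for }x<16 .
\]
Note that $\gamma(x)\to0$. The letter $f$ denotes a computable function, which may change from one occurrence to the next. All algorithms are deterministic.

\subsubsection{Bounds}

The VC-dimension of a graph is that of the family of its neighbourhoods.

\begin{theorem}\label{thm:main}
Given an integer $v\ge1$, a $k$-node pattern $H$, and an $n$-node host $G$ of VC-dimension at most $v$, one can compute $\hom(H,G)$, $\sub(H,G)$ and $\ind(H,G)$ in time
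\[
f(k)\cdot n^{O\left(k\sqrt{v\,\gamma(k)}\right)} .
\]
The constant in the exponent is absolute. For fixed $v$ the time is $f(k)\,n^{o(k)}$.
\end{theorem}

A class is \emph{hereditary} if it is closed under isomorphism and induced subgraphs. Every hereditary class with $2^{o(n^2)}$ labelled $n$-node graphs has bounded VC-dimension, and so does every class that excludes some $K_{t,t}$ as a subgraph (both follow from Lemma~\ref{lem:ramsey}). By Warren's bound on sign patterns~\cite{Warren}, the first condition covers semi-algebraic graphs of bounded complexity, such as intersection graphs of segments, boxes or balls in any fixed dimension. We know of no earlier $n^{o(k)}$ bound in this generality, even for cliques.

Our second result says that bounded VC-dimension is the exact boundary.

\begin{theorem}\label{thm:dichotomy}
Let $\cG$ be a hereditary class.
\begin{enumerate}
\item If $\cG$ has bounded VC-dimension, then $\ind(H,G)$ can be computed in time $f(k)\,n^{o(k)}$ for all $H$ and all $G\in\cG$.
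\item Otherwise, an algorithm computing $\ind(H,G)$ in time $f(k)\,n^{g(k)}$ for all $H$ and all $G\in\cG$ yields one that runs in time $f'(k)\,n^{\max(2,\,g(2k))}$ for all $H$ and all graphs $G$.
\end{enumerate}
\end{theorem}

Thus either induced copies can be counted in time $f(k)\,n^{o(k)}$ in all graphs, or the hereditary classes where this is possible are precisely those of bounded VC-dimension. We do not decide between these alternatives.

For hosts of bounded degeneracy, the number of nodes of the pattern can be replaced by its independence number.

\begin{theorem}\label{thm:degenerate}
Let $H$ have $k$ nodes and independence number $\alpha$, and let $G$ have $n$ nodes and degeneracy $d$. One can compute $\hom(H,G)$, $\sub(H,G)$ and $\ind(H,G)$ in time
\[
f(k,d)\cdot n^{O\left(\alpha\sqrt{\gamma(\alpha)}\right)} .
\]
\end{theorem}

The dag treewidth $\tau(H)$ that governs induced copies in~\cite{Bressan} is $\Theta(\alpha(H))$, as shown there. The exponent in Theorem~\ref{thm:degenerate} is therefore $o(\tau(H))$, uniformly over all patterns. Table~\ref{tab} compares the bounds.

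\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
host & exponent of $n$ for $\ind(H,G)$ & reference\\
\midrule
arbitrary & $\Theta(k)$ & \cite{NP}\\
bounded degeneracy & $k/4+O(1)$ & \cite{Bressan}\\
bounded degeneracy & $\alpha(H)+o(1)$ & \cite{Bressan,BR}\\
bounded VC-dimension & $k/(\log k)^{1/4-o(1)}$ & Theorem~\ref{thm:main}\\
bounded degeneracy & $\alpha(H)/(\log\alpha(H))^{1/4-o(1)}$ & Theorem~\ref{thm:degenerate}\\
\bottomrule
\end{tabular}
\caption{Upper bounds on the exponent.}\label{tab}
\end{table}

\subsubsection{Techniques}

All our upper bounds come from one statement about binary constraints. An \emph{instance} has variables $x_1,\dots,x_k$ with finite domains $D_1,\dots,D_k$, and a matrix $F_{ij}\colon D_i\times D_j\to\{0,1\}$ for each $i<j$. Its number of solutions is
\[
Z=\sum_{x\in D_1\times\dots\times D_k}\ \prod_{i<j}F_{ij}(x_i,x_j).
\]
The instance has \emph{dimension} at most $v$ if the rows of each $F_{ij}$, viewed as subsets of $D_j$, form a family of VC-dimension at most $v$. The condition applies to each matrix separately.

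\begin{theorem}\label{thm:csp}
Given $v\ge1$ and an instance with $k$ variables, domains of size at most $n$, and dimension at most $v$, one can compute $Z$ in time $f(k)\cdot n^{O(k\sqrt{v\gamma(k)})}$.
\end{theorem}

The proof has two parts. The first is \emph{sparsification}. We split each constraint into signed pieces, so that the number of bits needed to name a row of a piece is proportional to the number of bits that the row reveals about the other variable. A variable whose pieces reveal many bits is fixed by enumeration, and this can happen only rarely. Every other variable communicates with the rest through few bits. For any integer $C\ge1$, this writes $Z$ as a sum of about $n^{k/C}$ tensor networks with $O(vCk\log n)$ wires each.

The second part is \emph{contraction}. A network with $W$ wires, in which no node touches more than $W/Q$ of them, can be evaluated in time about $2^{O(\gamma(Q)W)}$. Balancing the two costs gives Theorem~\ref{thm:csp}.

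\subsection{Preliminaries and notation}

Graphs are finite and simple, $[k]=\{1,\dots,k\}$, and $n\ge2$. A graph has degeneracy at most $d$ if it has an acyclic orientation with outdegrees at most $d$. Such an orientation can be found in polynomial time.

A family $\mathcal F$ of subsets of $D$ \emph{shatters} $A\subseteq D$ if every subset of $A$ has the form $A\cap F$ with $F\in\mathcal F$. Its \emph{VC-dimension} is the largest size of a shattered set. Restricting the ground set or deleting members does not increase it. Besides elementary probability, we use two published results.

\begin{fact}[Haussler~\cite{Haussler}]\label{fact:packing}
Let $\mathcal F$ be a family of subsets of a nonempty finite set $D$, with VC-dimension at most $v$, and let $0<\eta\le1$. If any two members of $\mathcal F$ differ in more than $\eta|D|$ elements, then $|\mathcal F|\le e(v+1)(2e/\eta)^v$.
\end{fact}

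For $v\ge1$ and $\eta=2^{-\ell}$, this bound is at most $2^{v(\ell+5)}$.

\begin{fact}[see {\cite[Section 5.2.3]{Lovasz}} and~\cite{CDM}]\label{fact:basis}
Both $\sub(H,G)$ and $\ind(H,G)$ are finite linear combinations of numbers $\hom(H',G)$, with rational coefficients computable from $H$. Each $H'$ is obtained from $H$ by adding edges and then identifying sets of pairwise non-adjacent nodes.
\end{fact}

Each such $H'$ has at most $k$ nodes. It also satisfies $\alpha(H')\le\alpha(H)$, since an independent set of $H'$ lifts to one of $H$.

\begin{definition}
A \emph{tensor network} $\cN$ is a loopless multigraph, whose edges are called \emph{wires}, with a table $T_u$ at each node $u$. The table lists a rational number for every assignment of bits to the wires at $u$. The \emph{value} of $\cN$ is
\[
\val(\cN)=\sum_{\sigma\in\{0,1\}^{\text{wires}}}\ \prod_u T_u(\sigma|_u).
\]
\end{definition}

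To \emph{merge} a set of nodes is to replace it by one node, whose table is the product of their tables summed over the wires inside the set. This preserves the value. If $s$ wires touch the set, it takes $2^s$ operations up to polynomial factors.

\subsection{Related work}

\paragraph{Restricted hosts.}
Bressan and Roth~\cite{BR} classified the pattern classes for which counting copies or induced copies in degenerate hosts is fixed-parameter tractable. For induced copies they state the exponent $\alpha(H)$, with a lower bound of order $\alpha(H)/\log\alpha(H)$ under ETH. Directed hosts are treated in~\cite{BLR}, and subgraph-closed host classes in~\cite{BGMR}. These classifications ask when the exponent is bounded. Ours asks when it is sublinear.

\paragraph{The refutations of ETH.}
The algorithms of~\cite{OpenAI,Anthropic} count the solutions of a 3-CNF formula with $m$ clauses in time $2^{O(m/\sqrt{\log m})}$, up to polynomial factors. The former includes a contraction theorem for tensor networks with the same rate. We rely on the accounts of these works in~\cite{SS,Majdoddin,JMN}. According to~\cite{JMN}, they and~\cite{VWZ} rest on a decomposition of the equality function. The hyperclique hypothesis has also been refuted~\cite{ALPPW,Fischer}.

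Our contraction theorem (Theorem~\ref{thm:contract}) expresses the same phenomenon, with a slightly weaker rate, and the credit for that phenomenon belongs to those works. We need it for networks with a bounded number of very large nodes, so we prove it in full and use no statement from them. The proof uses the interpolation argument of Alman and Williams~\cite{AW} and the two-hop routing of Valiant and Brebner~\cite{VB}.

\paragraph{Sparsification and VC-dimension.}
Our sparsification theorem plays the role that the lemma of Impagliazzo, Paturi and Zane~\cite{IPZ} plays for CNF formulas. Its splitting of a constraint is the chaining method of empirical process theory~\cite{Dudley}. Its counting argument resembles that of Kleitman and Winston~\cite{KW}. Packing bounds also underlie the regularity lemmas for graphs of bounded VC-dimension~\cite{LS,FPS}. Those lemmas approximate the graph at a single scale, whereas we keep all scales and count exactly. The description of hereditary classes of unbounded VC-dimension that we use in the lower bound is known~\cite{BLLPT}.

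\subsection{Organisation}

Section~\ref{sec:toy} explains the idea on an example. Section~\ref{sec:sparse} proves the sparsification theorem and Section~\ref{sec:contract} the contraction theorem. Section~\ref{sec:wrap} derives the upper bounds, and Section~\ref{sec:lb} proves the lower bound.

\section{Exploiting bounded VC-dimension}\label{sec:toy}

Suppose every constraint is a comparison $g_{ij}(x_i)>h_{ij}(x_j)$. Here $h_{ij}$ is a bijection from $D_j$ to $\{0,\dots,n-1\}$, the function $g_{ij}$ takes values in the same set, and $n$ is a power of two. Different constraints may order the domains in unrelated ways. Checking all of them directly requires $x_i$ to send $\log n$ bits to each other variable.

For a fixed $x_i$, the allowed values of $x_j$ form an initial segment. This segment is a disjoint union of dyadic intervals, with at most one of each length $n/2^\ell$. So the constraint is a sum of $\log n$ pieces, one for each \emph{level} $\ell$. The piece of level $\ell$ has two properties:
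\begin{enumerate}
\item[(i)] it depends on $x_i$ only through the first $\ell$ bits of $g_{ij}(x_i)$;
\item[(ii)] once $x_i$ is fixed, it leaves at most a $2^{-\ell}$ fraction of $D_j$.
\end{enumerate}

Take the first variable, and choose a level $\ell_j$ for each of its constraints. There are only $(\log n)^{k-1}$ choices, and we sum over all of them. If $\sum_j\ell_j<C\log n$, then by (i) the variable has to send fewer than $C\log n$ bits in total. Otherwise we try all $n$ of its values, and by (ii) the product of the remaining domain sizes drops by a factor $n^C$. We then treat the second variable in the same way, splitting its constraints with respect to the \emph{new} domains, and continue. The product of the domain sizes starts at $n^k$, so at most $k/C$ variables are ever enumerated.

For a random $0/1$ matrix this fails: naming a row takes $\log n$ bits, but the row only halves the domain. We show next that bounded VC-dimension is enough to recover (i) and (ii), provided the pieces may have negative entries.

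\section{Sparsification}\label{sec:sparse}

Throughout this section $\lambda=\lceil\log n\rceil$.

\begin{theorem}\label{thm:sparse}
Let $k,v,C\ge1$ be integers, suppose $\lambda\ge7k$, and put $W=4vCk\lambda$. Given an instance with $k$ variables, domains of size at most $n$, and dimension at most $v$, one can compute a list of tensor networks such that:
\begin{enumerate}
\item their values sum to $Z$;
\item each has at most $W$ wires, maximum degree at most $2W/\sqrt k$, and integer entries of absolute value at most $n$.
\end{enumerate}
The running time, and hence the length of the list, is at most $f(k)\,n^{k/C+\sqrt k+O(1)}\,2^{O(W/\sqrt k)}$.
\end{theorem}

\subsection{Splitting a constraint}

\begin{lemma}\label{lem:chain}
Let $F\colon D\times D'\to\{0,1\}$, with $1\le|D|,|D'|\le n$, have rows of VC-dimension at most $v$. In time $\poly(n)$ one can write $F=\sum_{\ell=0}^{\lambda+1}\Delta^\ell$, where each $\Delta^\ell$ has entries in $\{-1,0,1\}$ and
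\begin{enumerate}
\item[(i)] $\Delta^\ell$ has at most $2^{2v(\ell+5)}$ distinct rows;
\item[(ii)] every row of $\Delta^\ell$ has at most $2^{2-\ell}|D'|$ nonzero entries.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $\ell$, greedily choose a maximal set $N_\ell$ of rows of $F$ whose pairwise Hamming distances exceed $2^{-\ell}|D'|$. By Fact~\ref{fact:packing}, $|N_\ell|\le2^{v(\ell+5)}$. By maximality, for each $x\in D$ we can choose $\pi_\ell(x)\in N_\ell$ at distance at most $2^{-\ell}|D'|$ from the row of $x$. For $\ell=\lambda+1$ this distance is less than $1$, so $\pi_{\lambda+1}(x)$ is the row itself.

Let the row of $x$ in $\Delta^0$ be $\pi_0(x)$. For $\ell\ge1$, let its row in $\Delta^\ell$ be $\pi_\ell(x)-\pi_{\ell-1}(x)$. The sum telescopes to $F$, and both claims are clear for $\ell=0$. For $\ell\ge1$ there are at most $|N_\ell||N_{\ell-1}|$ distinct rows. By the triangle inequality, each has at most $3\cdot2^{-\ell}|D'|$ nonzero entries.
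\end{proof}

\subsection{Proof of Theorem~\ref{thm:sparse}}

We may assume that no domain is empty. The algorithm processes the variables in order and branches at each one.

\paragraph{States.}
A \emph{state at step $i$}, for $1\le i\le k+1$, has a set $A\subseteq[i-1]$ of \emph{deferred} variables. Its \emph{live} variables are those in $A\cup\{i,\dots,k\}$. It also has:
\begin{itemize}
\item a scalar $s\in\{-1,0,1\}$;
\item for each live $j$, a current domain $D_j$, which is a nonempty subset of the original one, and a weight $w_j\colon D_j\to\{-1,0,1\}$;
\item for each $h\in A$ and each live $j>h$, a matrix $\Delta_{hj}\colon D_h\times D_j\to\{-1,0,1\}$ and an integer $\beta_{hj}$ such that $\Delta_{hj}$ has at most $2^{\beta_{hj}}$ distinct rows.
\end{itemize}
We maintain the invariant
\begin{equation}\label{eq:out}
\sum_j\beta_{hj}\le4vC\lambda\qquad\text{for every }h\in A.
\end{equation}
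The value of the state is
\[
s\sum_x\ \prod_{j\text{ live}}w_j(x_j)\prod_{\substack{h\in A,\ j\text{ live}\\ h<j}}\Delta_{hj}(x_h,x_j)\prod_{i\le j<j'\le k}F_{jj'}(x_j,x_{j'}),
\]
where $x$ ranges over the current domains of the live variables. The initial state has $i=1$, $A=\emptyset$, and scalar and weights equal to $1$. Its value is $Z$.

To \emph{fix} a live variable $j$ to $a\in D_j$, we substitute $x_j=a$ and multiply $s$ by $w_j(a)$. Each matrix involving $x_j$ becomes a function of one other variable, and we multiply it into that variable's weight. Summing the resulting values over $a\in D_j$ gives back the original value.

\paragraph{One step.}
Consider a state at step $i\le k$. For each $j>i$, apply Lemma~\ref{lem:chain} to the restriction of $F_{ij}$ to the current domains, obtaining $F_{ij}=\sum_\ell\Delta_{ij}^\ell$. Expanding the product over $j$ writes the value as a sum over level vectors $(\ell_j)_{j>i}$. In the term of a given level vector, each $F_{ij}$ is replaced by $\Delta_{ij}^{\ell_j}$. We treat that term as follows.
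\begin{description}
\item[Light case: $\sum_j\ell_j<C\lambda+2k$.] Add $i$ to $A$, with $\Delta_{ij}=\Delta_{ij}^{\ell_j}$ and $\beta_{ij}=2v(\ell_j+5)$. Then $\sum_j\beta_{ij}\le2v(C\lambda+7k)\le4vC\lambda$, so \eqref{eq:out} holds.
\item[Heavy case: $\sum_j\ell_j\ge C\lambda+2k$.] For each $a\in D_i$, create a state by fixing $i$ to $a$. For every $j>i$, replace $D_j$ by the support of $\Delta_{ij}^{\ell_j}(a,\cdot)$. This removes only values of weight zero. Discard the state if a domain becomes empty.
\end{description}
Restricting a domain does not increase the number of distinct rows of any matrix. So we obtain valid states at step $i+1$, and their values sum to the value of their parent. The matrices $F_{jj'}$ with $j>i$ have only been restricted, so Lemma~\ref{lem:chain} still applies to them.

\paragraph{The number of states.}
For a state at step $i$ put $\Phi=\prod_{j\ge i}|D_j|$. Initially $\Phi\le n^k$. Along a branch, $\Phi$ never increases and is always at least $1$. By Lemma~\ref{lem:chain}(ii), a heavy step multiplies $\Phi$ by at most
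\[
\prod_{j>i}2^{2-\ell_j}\le2^{-C\lambda}\le n^{-C}.
\]
Hence a branch has at most $k/C$ heavy steps. A branch is determined by its level vectors and by the values chosen in its heavy steps. Each step therefore has at most
\[
(\lambda+2)^{k^2}n^{k/C}\le f(k)\,n^{k/C+1}
\]
states, and generating them takes time $f(k)\,n^{k/C+O(1)}$.

\paragraph{From final states to networks.}
Take a state at step $k+1$, where all live variables are deferred. By \eqref{eq:out}, $\sum_{h,j}\beta_{hj}\le W$. So at most $\sqrt k$ variables $j$ satisfy $\sum_h\beta_{hj}>W/\sqrt k$. Fix these variables in all possible ways, which gives at most $n^{\sqrt k}$ states.

We turn each resulting state into a network. It has one node for each live variable, and an isolated node holding the scalar $s$. Join $h<j$ by $\beta_{hj}$ wires, and write $\sigma_{hj}$ for the bit string on them. Give the distinct rows of $\Delta_{hj}$ distinct labels in $\{0,1\}^{\beta_{hj}}$, and let $\lab_{hj}(x)$ be the label of the row of $x$. Let $\widehat\Delta_{hj}(\sigma_{hj},\cdot)$ be the row with label $\sigma_{hj}$, or the zero row if there is none. The table at $j$ is
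\[
T_j(\sigma|_j)=\sum_{x\in D_j}w_j(x)\prod_{h<j}\widehat\Delta_{hj}(\sigma_{hj},x)\prod_{j'>j}\mathbf 1\big[\sigma_{jj'}=\lab_{jj'}(x)\big],
\]
where $h$ and $j'$ range over live variables.

Expand the product of the tables. For each choice of the values $x_j$, exactly one assignment of the wires satisfies all the indicators. That assignment contributes $s\prod_jw_j(x_j)\prod_{h<j}\Delta_{hj}(x_h,x_j)$. So the network has the same value as the state.

There are at most $W$ wires, and every degree is at most $W/\sqrt k+W/k\le2W/\sqrt k$. The entries have absolute value at most $n$. Writing the tables takes time $\poly(k,n)\,2^{O(W/\sqrt k)}$.\qed

\section{Contracting tensor networks}\label{sec:contract}

\begin{theorem}\label{thm:contract}
Given $Q\ge1$, $W$, and a tensor network with integer tables, at most $W$ wires, and maximum degree at most $W/Q$, one can compute its value in time $f(Q)\,2^{O(\gamma(Q)W)}$ times a polynomial in the length of the input.
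\end{theorem}

The algorithm works in rounds. In each round it colours the nodes and pairs up wires, so that exchanging the ends within each pair would leave very few wires between different colours. An algebraic identity performs this exchange, up to an error term of low rank. The exchanged networks are cheap to evaluate. The error term is a sum of networks with fewer wires, which go to the next round.

Fix an integer $K\ge2$, the number of colours, and put $R=K^6$. For an integer $b\ge1$, call a network \emph{$(q,b)$-uniform} if it has exactly $q$ nodes and any two nodes are joined by at most $b$ wires. We write $M=q^2b$. Such a network has at most $M/2$ wires, and its degrees are at most $qb=M/q$.

\subsection{Pairing the wires}

\begin{lemma}\label{lem:pair}
Let a $(q,b)$-uniform network with $q\ge R^2$ have its nodes partitioned into groups of size $R$, with the groups linearly ordered. In time $f(q)\poly(M)$ one can find a $K$-colouring of the nodes and a set of disjoint pairs of wires such that:
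\begin{enumerate}
\item[(a)] each colour is used on at most $2q/K$ nodes;
\item[(b)] for each pair there are groups $\Gamma<\Gamma'$ and colours $a\ne a'$ such that one wire goes from colour $a$ in $\Gamma$ to colour $a'$ in $\Gamma'$, and the other goes from colour $a'$ in $\Gamma$ to colour $a$ in $\Gamma'$;
\item[(c)] at most $2M/K$ unpaired wires join nodes of different colours.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a uniformly random colouring. For groups $\Gamma<\Gamma'$ and colours $a<a'$, form as many pairs as in (b) as possible. The number of wires of these two kinds that remain unpaired is $|Y|$, where
\[
Y=\sum_{u\in\Gamma,\,u'\in\Gamma'}m_{uu'}\,\xi_{uu'}.
\]
Here $m_{uu'}\le b$ is the number of wires between $u$ and $u'$, and
\[
\xi_{uu'}=\mathbf 1[\chi(u)=a,\ \chi(u')=a']-\mathbf 1[\chi(u)=a',\ \chi(u')=a].
\]
Each $\xi_{uu'}$ has mean zero and absolute value at most $1$. Two of them are independent unless they share a node. Thus $\mathbb E[Y^2]\le2R^3b^2$, and $\mathbb E|Y|\le\sqrt2R^{3/2}b$.

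There are at most $(q/R)^2K^2/4$ choices of $\Gamma,\Gamma',a,a'$. So the expected sum of all the $|Y|$ is at most
\[
\frac{\sqrt2}{4}\cdot\frac{K^2M}{\sqrt R}=\frac{\sqrt2}{4}\cdot\frac MK .
\]
By Markov's inequality, the sum exceeds $M/K$ with probability less than $1/2$. By Chebyshev's inequality and a union bound, (a) fails with probability at most $K^2/q<1/2$. Some colouring avoids both events, and we find it by trying all $K^q$ colourings.

The only wires not yet counted in (c) lie inside groups. There are at most $qRb=MR/q\le M/K$ of these.
\end{proof}

\subsection{A decomposition of the identity}

Consider $P$ pairs of bits, and matrices indexed by $(\{0,1\}^2)^P$. Let $S_i$ be the permutation matrix that exchanges the two bits of the $i$-th pair. For $J\subseteq[P]$ let $S_J=\prod_{i\in J}S_i$. The $S_i$ are commuting involutions.

On a single pair, the exchange has eigenvectors $e_{00}$, $e_{11}$, $e_{01}+e_{10}$ with eigenvalue $1$, and $e_{01}-e_{10}$ with eigenvalue $-1$. Kronecker products of these four vectors form an orthogonal basis. The \emph{weight} of a basis vector is its number of factors $e_{01}-e_{10}$. Let $E_{P,w}$ be the orthogonal projection onto the span of the basis vectors of weight $w$. Hoeffding's inequality gives, for $P\ge1$,
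\begin{equation}\label{eq:rank}
\rank E_{P,w}=\binom Pw3^{P-w}=4^P\Pr\big[\mathrm{Bin}(P,\tfrac14)=w\big]\le2^{\,2P-2(w-P/4)^2/P}.
\end{equation}

\begin{lemma}\label{lem:identity}
Let $t\ge1$, and divide the $P$ pairs into nonempty blocks of sizes $P_1,\dots,P_r$. There are rational numbers $c_J$ and $c'_{\mathbf w}$, each computable in time $\poly(P,t)$, such that
\begin{equation}\label{eq:identity}
I=\sum_{\substack{J\subseteq[P]\\|J|\le2t}}c_J\,S_{[P]\setminus J}\;+\;\sum_{\mathbf w}c'_{\mathbf w}\bigotimes_{g=1}^rE_{P_g,w_g}.
\end{equation}
The second sum is over integer vectors $\mathbf w$ with $0\le w_g\le P_g$ and $|\sum_gw_g-P/4|>t$. Each such vector satisfies
\begin{equation}\label{eq:saving}
\sum_g\log\rank E_{P_g,w_g}\le2P-2t^2/P .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=\sum_i(I-S_i)/2$. On a basis vector of weight $w$, the matrix $\Lambda$ acts as the scalar $w$ and $S_{[P]}$ acts as $(-1)^w$. By interpolation, there is a polynomial $p$ of degree at most $2t$ with $p(w)=(-1)^w$ for all integers $w\in[P/4-t,\,P/4+t]$.

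Put $B=p(\Lambda)S_{[P]}$. Since $S_i^2=I$, expanding $p(\Lambda)$ gives a combination $\sum_{|J|\le2t}c_JS_J$. By symmetry $c_J$ depends only on $|J|$, so it can be computed in polynomial time. As $S_JS_{[P]}=S_{[P]\setminus J}$, the matrix $B$ is the first sum in \eqref{eq:identity}.

For the remainder we have
\[
I-B=\sum_{w=0}^P\big(1-(-1)^wp(w)\big)E_{P,w},
\]
and the coefficient vanishes when $|w-P/4|\le t$. Moreover, $E_{P,w}$ is the sum of $\bigotimes_gE_{P_g,w_g}$ over all $\mathbf w$ with $\sum_gw_g=w$. This proves \eqref{eq:identity}.

Finally, the Cauchy--Schwarz inequality gives
\[
\sum_g\frac{(w_g-P_g/4)^2}{P_g}\ \ge\ \frac{\big(\sum_gw_g-P/4\big)^2}{P}\ >\ \frac{t^2}P .
\]
Together with \eqref{eq:rank}, this proves \eqref{eq:saving}.
\end{proof}

\subsection{One round}

\begin{lemma}\label{lem:round}
Let $\cN$ be a $(q,b)$-uniform network with $s$ wires, where $q\ge R^2$ is a multiple of $R$. With $f(q)\,(M+1)^{q^2}2^{O(M(\log K)/K)}$ arithmetic operations, one can compute a number $z$, at most $(M+1)^{q^2}$ networks $\cN_{\mathbf w}$, and coefficients $c'_{\mathbf w}$, such that
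\[
\val(\cN)=z+\sum_{\mathbf w}c'_{\mathbf w}\val(\cN_{\mathbf w}).
\]
Each $\cN_{\mathbf w}$ is $(q/R,\,R^2b)$-uniform and has at most $s-7M/K^2$ wires.
\end{lemma}

\begin{proof}
Form groups of $R$ nodes and apply Lemma~\ref{lem:pair}. Let $P\le M/4$ be the number of pairs. Put two pairs in the same block if they join the same two groups. The number of blocks is $r\le q^2/R^2\le M/K^2$.

Cut every paired wire. Let its end in the earlier group read a bit of $\sigma$, and its end in the later group the corresponding bit of $\sigma'$, where $\sigma,\sigma'\in(\{0,1\}^2)^P$. For a matrix $X$, let $\cN[X]$ be the sum of $X(\sigma,\sigma')$ times the product of the tables, taken over $\sigma$, $\sigma'$ and the unpaired wires. Then $\cN[X]$ is linear in $X$, and $\cN[I]=\val(\cN)$. Apply Lemma~\ref{lem:identity} with $t=M/K$. (If $P=0$, there is only the term $I=S_\emptyset$.)

\emph{The exchanged terms.} The number $\cN[S_{[P]\setminus J}]$ is the value of a network with the same tables as $\cN$, in which the two wires of each pair outside $J$ have exchanged their later ends. By Lemma~\ref{lem:pair}(b), each wire of such a pair now joins two nodes of the same colour. By (c), at most $2|J|+2M/K\le6M/K$ wires join different colours.

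Enumerate the bits on those wires. For each choice, the sum factorises over the $K$ colour classes. By (a), each class touches at most $(2q/K)(M/q)=2M/K$ wires, so we evaluate it by exhaustive search. One set $J$ thus costs $f(q)\poly(M)\,2^{8M/K}$ operations. The number of sets $J$ is at most
\[
\sum_{i\le2M/K}\binom Mi\le(eK/2)^{2M/K}.
\]
So we can compute $z=\sum_Jc_J\,\cN[S_{[P]\setminus J}]$ within the stated bound.

\emph{The low-rank terms.} There are at most $(M+1)^{q^2}$ vectors $\mathbf w$. Fix one. For each block $g$, put $s_g=\lceil\log\rank E_{P_g,w_g}\rceil\le2P_g$. Factor $E_{P_g,w_g}=U_gV_g$ with inner dimension $2^{s_g}$. To do so, take the basis vectors of weight $w_g$ as the columns of $U_g$ and their dual vectors as the rows of $V_g$, and pad with zeros.

Regard $U_g$ and $V_g$ as two new nodes, joined by $s_g$ wires. Attach $U_g$ to the earlier ends of the wires in block $g$, and $V_g$ to their later ends. The resulting network has value $\cN[\bigotimes_gE_{P_g,w_g}]$. Merge each group with the new nodes attached to it, and call the result $\cN_{\mathbf w}$. Each merge involves at most $2Rqb\le2M/R$ wires, so it fits in the stated bound.

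The network $\cN_{\mathbf w}$ has $q/R$ nodes. Between the two groups of block $g$, we have replaced $2P_g$ wires by $s_g\le2P_g$ wires. So any two nodes are joined by at most $R^2b$ wires. By \eqref{eq:saving}, the total number of wires has decreased by at least
\[
2P-\sum_gs_g\ \ge\ \frac{2t^2}P-r\ \ge\ \frac{8M}{K^2}-\frac M{K^2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:contract}}

If $Q<2^{24}$, exhaustive search meets the bound. Otherwise let $K\ge2$ be the largest integer with $q_0:=R^{K^2}=K^{6K^2}\le Q$. Then $K=\Theta(\sqrt{\log Q/\log\log Q})$, and so $(\log K)/K=O(\gamma(Q))$. We may assume $W\ge q_0^3$, since otherwise $2^W\le f(Q)$.

\paragraph{Making the network uniform.}
Distribute the nodes among $q_0$ cells, always adding the next node to a cell of least total degree. Each cell ends with total degree at most $2W/q_0+W/Q\le3W/q_0$. Merge each cell into one node. An empty cell becomes an isolated node with entry $1$.

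For any two cells, assign the wires between them to the $q_0$ cells as evenly as possible, and call the assigned cell the \emph{relay} of the wire. If the relay is not an end of the wire, replace the wire by two wires through the relay. Multiply the relay's table by the indicator that these two wires carry the same bit. This preserves the value.

A wire between cells $c$ and $c'$ now comes from an old wire at $c$ with relay $c'$, or from an old wire at $c'$ with relay $c$. There are at most $3W/q_0^2+q_0\le4W/q_0^2$ of each kind. So the network is $(q_0,b_0)$-uniform with $b_0=\lfloor8W/q_0^2\rfloor$, and $M=q_0^2b_0\le8W$. This preparation takes $2^{O(W/q_0)}$ operations, up to polynomial factors.

\paragraph{The recursion.}
Apply Lemma~\ref{lem:round} recursively. The parameter $M$ does not change, because $(q/R)^2R^2b=q^2b$. A network at depth $j$ has $R^{K^2-j}$ nodes and at most $M/2-7jM/K^2$ wires. The number of wires is nonnegative, so $j\le K^2/14$. In particular, every network that arises has at least $R^2$ nodes, and the lemma applies to it. The recursion ends when the lemma returns no networks.

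The total number of networks is at most $(M+1)^{q_0^2K^2}\le f(Q)\,2^{M/K}$. Hence the number of operations is
\[
f(Q)\,2^{O(M(\log K)/K)}=f(Q)\,2^{O(\gamma(Q)W)}.
\]

It remains to bound the size of the numbers. The entries of $U_g$ and $V_g$ are $0$ or $\pm2^{-i}$ with $0\le i\le M$, so all table entries are dyadic rationals. A round multiplies their bit length by $O(R)$ and adds $O(M)$, and there are at most $K^2$ rounds. The coefficients $c_J$ and $c'_{\mathbf w}$ have $\poly(M)$ bits and a common denominator of $\poly(M)$ bits in each round. Every number therefore has bit length at most $f(Q)$ times a polynomial in $W$ and the input length.\qed

\section{The upper bounds}\label{sec:wrap}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Write $\gamma=\gamma(k)$. If $v\gamma\ge1$, exhaustive search meets the bound. It also does if $\lceil\log n\rceil<7k$, since then $n^k\le f(k)$. Otherwise $k\ge16$, and we apply Theorem~\ref{thm:sparse} with $C=\lceil(v\gamma)^{-1/2}\rceil$.

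We evaluate each network by Theorem~\ref{thm:contract} with $Q=\sqrt k/2$, and add the results. We have $\gamma(Q)=O(\gamma)$ and $1/\sqrt k=O(\gamma)$. Since $W=4vCk\lceil\log n\rceil$, the total time is
\[
f(k)\,n^{k/C+\sqrt k+O(1)}\,2^{O(\gamma W)}=f(k)\,n^{O(k/C+\sqrt k+\gamma vCk)}=f(k)\,n^{O(k\sqrt{v\gamma})}.\qedhere
\]
\end{proof}

In the next two proofs we pad an instance to a prescribed number of variables. This is done by adding variables with one-element domains and all-ones constraints.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Fact~\ref{fact:basis}, it suffices to compute $\hom(H',G)$ for graphs $H'$ with at most $k$ nodes. Take one variable with domain $V(G)$ for each node of $H'$. Let $F_{ij}$ be the adjacency matrix of $G$ if $ij$ is an edge of $H'$, and the all-ones matrix otherwise. The solutions are the homomorphisms, and the dimension is at most $v$. Pad to $k$ variables and apply Theorem~\ref{thm:csp}.
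\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degenerate}]
We may assume $d\ge1$. By Fact~\ref{fact:basis}, it suffices to compute $\hom(H',G)$ for graphs $H'$ with at most $k$ nodes and $\alpha(H')\le\alpha$.

We begin as in~\cite{Bressan}. Give $G$ an acyclic orientation $\vec G$ with outdegrees at most $d$. Each homomorphism pulls this orientation back to an acyclic orientation of $H'$. So $\hom(H',G)$ is the sum of $\hom(\vec H,\vec G)$ over the acyclic orientations $\vec H$ of $H'$.

Fix $\vec H$. Its sources form an independent set, so there are at most $\alpha$ of them. For a source $u$, let $\vec H_u$ be the subgraph induced by the nodes reachable from $u$. Let $D_u$ be the set of homomorphisms from $\vec H_u$ to $\vec G$. Following a spanning tree rooted at $u$ shows that $|D_u|\le nd^{k}$, and lists $D_u$ in time $f(k,d)\poly(n)$.

Let $F_{uu'}(\phi,\phi')=1$ if $\phi$ and $\phi'$ agree on the nodes common to $\vec H_u$ and $\vec H_{u'}$, and $0$ otherwise. Every node and every arc of $\vec H$ lies in some $\vec H_u$. So the solutions of this instance correspond bijectively to the homomorphisms from $\vec H$ to $\vec G$.

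Any two rows of $F_{uu'}$ are equal or disjoint. Such a family cannot shatter two elements, so the dimension is at most $1$. Pad to $\alpha$ variables and apply Theorem~\ref{thm:csp} with domain size $nd^k$.
\end{proof}

The last proof uses only that the constraints are agreement conditions. It therefore also counts the tuples in the natural join of any $t$ relations with at most $N$ tuples each. The time is $f(t)\,N^{O(t\sqrt{\gamma(t)})}$, times a polynomial in the input length, whatever the number of attributes.

\section{Lower bounds}\label{sec:lb}

A \emph{type} specifies, for each of the two sides of a bipartite graph, whether it should be a clique or an independent set. To \emph{fill} a bipartite graph is to add the edges inside its sides that the type prescribes. The next lemma is known~\cite{BLLPT}, and we include the short argument.

\begin{lemma}\label{lem:ramsey}
Let $\cG$ be hereditary and of unbounded VC-dimension. There is a type such that $\cG$ contains every bipartite graph filled according to it.
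\end{lemma}

\begin{proof}
Call a set homogeneous if it is a clique or an independent set. Given $s$, use Ramsey's theorem to choose $r$ so that every graph on $r$ nodes has a homogeneous set of size $s$. Subsets of shattered sets are shattered. So, again by Ramsey's theorem, some $G\in\cG$ has a homogeneous shattered set $A$ of size $2s\cdot2^r$.

Label the nodes of $A$ by strings in $\{0,1\}^r$, using each string $2s$ times. For $i\in[r]$, choose a node $y_i$ whose neighbours in $A$ are exactly the nodes with $i$-th bit $1$. The $y_i$ are distinct, so $s$ of them form a homogeneous set $Y$.

For every $Y'\subseteq Y$, at least $s$ nodes of $A\setminus Y$ have neighbourhood exactly $Y'$ in $Y$. Hence $G$ contains, as an induced subgraph, every bipartite graph with sides of size at most $s$, filled according to the type of $(A,Y)$. One of the four types occurs for infinitely many $s$, and that type proves the lemma.
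\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Part 1 is Theorem~\ref{thm:main}. For part 2, fix a type as in Lemma~\ref{lem:ramsey}. Let $H$ be a pattern on the node set $[k]$, and let $G$ be any $n$-node graph.

Build a bipartite graph whose sides $X$ and $Y$ are copies of $[k]\times V(G)$. Join $(i,u)\in X$ to $(j,u')\in Y$ in either of the following cases:
\begin{itemize}
\item $i=j$ and $u=u'$;
\item $i\ne j$, $u\ne u'$, and $uu'\in E(G)$ if and only if $ij\in E(H)$.
\end{itemize}
Filling this graph gives a graph $G^*\in\cG$ with $2kn$ nodes. Let $H^*$ be $K_{k,k}$ filled according to the same type. Colour each node of $G^*$ by its side and its first coordinate, which uses $2k$ colours.

Consider a set with one node of each colour. Inside the two sides it has exactly as many edges as $H^*$ has inside its sides. Comparing the numbers of edges, the set induces a copy of $H^*$ if and only if all $k^2$ edges between the sides are present. By construction, this happens exactly when both sides describe the same map $[k]\to V(G)$ and that map is an isomorphism from $H$ to an induced subgraph of $G$. So the number of induced copies of $H^*$ that use all colours is $|\mathrm{Aut}(H)|\cdot\ind(H,G)$.

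For a set $I$ of colours, let $G^*_I$ be the subgraph induced by the nodes with colours in $I$. Inclusion--exclusion gives
\[
|\mathrm{Aut}(H)|\cdot\ind(H,G)=\sum_I(-1)^{2k-|I|}\ind(H^*,G^*_I).
\]
Every $G^*_I$ belongs to $\cG$. So $4^k$ calls to the assumed algorithm, with a $2k$-node pattern and hosts of at most $2kn$ nodes, determine $\ind(H,G)$. Building the hosts takes time $f(k)\,n^2$.
\end{proof}

\section{Conclusions}

Among hereditary host classes, bounded VC-dimension is sufficient for counting all $k$-node patterns in time $f(k)\,n^{o(k)}$. It is also necessary, unless such a bound holds for all graphs. Our algorithms are of asymptotic interest only, since the exponent becomes smaller than the known ones only for extremely large patterns.

Two questions remain. The first is whether arbitrary hosts require an exponent linear in $k$. Theorem~\ref{thm:dichotomy} reduces every hereditary class of unbounded VC-dimension to this single question. The second is the true rate within the classes of bounded VC-dimension. Our exponent $k/(\log k)^{1/4-o(1)}$ is still above $k/\log k$, the scale of the lower bounds formerly derived from ETH. The problem posed in~\cite{Bressan} of finding the exact exponent of each pattern also remains open. Theorem~\ref{thm:degenerate} shows that, for induced copies, the answer is asymptotically smaller than the dag treewidth.

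\end{document}
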